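\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lmm}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Hy}[Th]{Hypothesis}
\newtheorem{Defn}[Th]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Lie}{{\cal L}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\title{A Smooth Time Homogeneous Flow to Meet Two Given Marginals: Moser's Theorem with an Autonomous Vector Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\mu_0$ and $\mu_1$ be probability laws with smooth positive densities, either on a closed connected manifold or on $\R^d$ with $d\geq 2$. It is shown that there is a smooth, complete vector field $X$, not depending on time, whose flow satisfies
\[ (\varphi^1_X)_*\mu_0=\mu_1 .\]
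Moser's theorem gives such a transport with a time dependent field, while the autonomous fields previously constructed for $d\geq2$ are in general only measurable. The proof adapts Noble's approach to time homogeneous diffusions with a given marginal. The problem is first solved at an independent exponential time, and the clock is then changed to reach a deterministic time. The new clock is in general singular at saddles and sinks, and the main work is to remove these singularities.
\end{abstract}

\section{Introduction}
\subsection{Results and Method of Proof}

Let $M$ be a manifold of dimension $d$ and let $\mu_0,\mu_1$ be probability measures on $M$. Smooth means $C^\infty$, and the flow of a vector field $X$ is written $\varphi^t_X$.

\begin{Hy}[Hypothesis on the state space and the marginals]\label{hy}\
\begin{enumerate}
\item Either $M$ is closed (compact, without boundary) and connected, or $M=\R^d$ with $d\geq2$.
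\item In every chart, $\mu_0$ and $\mu_1$ have smooth, strictly positive densities.
\end{enumerate}
\end{Hy}

\noindent The problem is to find a smooth complete vector field $X$ such that the solution of $\dot z_t=X(z_t)$, started with law $\mu_0$, has law $\mu_1$ at time $1$. That is,
\begin{equation}\label{eqmain} (\varphi_X^1)_*\mu_0=\mu_1. \end{equation}
The main result is that Hypothesis~\ref{hy} suffices (Theorems~\ref{thclosed} and~\ref{thrd}). Throughout,
\[ \nu=\mu_0-\mu_1,\qquad \ell=\log\frac{d\mu_1}{d\mu_0}. \]

\paragraph{Remarks on Hypothesis~\ref{hy}}
\begin{enumerate}
\item Nothing is assumed about tails, orientability, the size of $\ell$ or the critical set of $\ell$. The problem is invariant under diffeomorphisms, so any open convex subset of $\R^d$ may replace $\R^d$. Rescaling $X$ gives any other terminal time.

\item\label{remline} The real line has to be excluded, for a classical reason. Let $X_0$ be a compactly supported field which is positive on $(0,1)$, vanishes at $0$ and $1$, and is affine near both points. Take $x_0\in(0,1)$, $x_1=\varphi^1_{X_0}(x_0)$, and a diffeomorphism $S\neq{\rm id}$ supported in $(x_0,x_1)$. Put $T=\varphi^1_{X_0}\circ S$ and $\mu_1=T_*\mu_0$. If a $C^1$ field $X$ solves~\eqref{eqmain}, then $\varphi^1_X=T$ by monotonicity, so $T_*X=X$. A $C^1$ field invariant under a linear contraction of the line is linear, so $X=X_0$ near $0$ and $1$. Invariance extends this equality to $(0,x_1]$ and to $[x_1,1)$. Hence $S_*X_0=X_0$, which forces $S={\rm id}$.
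\end{enumerate}

\noindent For $d\geq2$ the argument has four stages.
\begin{enumerate}
\item The terminal time is replaced by an independent exponential time. The problem becomes a linear equation, which is solved by a field $Z$ along whose orbits a Morse function increases.
\item The orbits of $Z$ are kept, and only the speed along them is changed. For a deterministic time, the speed must be a fixed point of an explicit operator. The fixed point is constructed outwards from the source of $Z$. On $\R^d$ this completes the proof, unless $\mu_0=\mu_1$ near infinity.
\item At a saddle or a sink, the clock that arrives need not extend smoothly. It is replaced by a slow interpolation to a smooth clock. This makes a small error in the terminal law.
\item The error is removed exactly by a change of coordinates. This is possible because, where $d\ell\neq0$, a pair of measures is locally determined by the distribution of $\ell$, and this distribution can be corrected without changing the flow.
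\end{enumerate}

\subsection{Background}
Cox, Hobson and Ob\l\'oj~\cite{CHO} (2011) constructed time homogeneous generalised diffusions with a given law at an exponential time. Deterministic times were treated by Noble~\cite{N1} (2013) and by Ekstr\"om, Hobson, Janson and Tysk~\cite{EHJT} (2013). Noble~\cite{N2} added drift and killing. The plan of the first two stages above is taken from~\cite{N1,N2}: solve the exponential problem, keep the paths, and find the clock for a deterministic time as a fixed point. Those articles concern one dimensional diffusions and use the Schauder theorem. Here a smooth fixed point need not exist for the first choice of paths, and the last two stages take the place of that theorem.

Moser~\cite{Mo} (1965) proved that two volume forms of equal mass on a closed connected manifold are related by the flow of a \emph{time dependent} field. Greene and Shiohama~\cite{GS} (1979) treated open manifolds, and Dacorogna and Moser~\cite{DM} (1990) treated domains. By Thurston's simplicity theorem~\cite{Thu} (1974), Moser's map is a finite product of time one maps of autonomous fields. One cannot expect it to be a single such map, since Palis~\cite{Pa} (1974) showed that these form a meagre set of $C^1$ diffeomorphisms.

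The closest earlier work is that of De Nitti and Fern\'andez-Real~\cite{DF} (2024), who study~\eqref{eqmain} itself. On the line they realise the monotone transport by solving a linear functional equation, of which~\eqref{eqfix} below is a version. For $d\geq2$ they apply this on the rays of Sudakov's decomposition, which gives a measurable field with no regularity across the rays. To my knowledge, the existence of a smooth field, or even a Lipschitz one, for general smooth marginals in dimension $d\geq2$ has remained open.

Several ingredients have precedents. The obstruction in Remark~\ref{remline} is the Mather invariant; see Kopell~\cite{Ko} and Mather~\cite{Ma}. Bonatti, Crovisier, Vago and Wilkinson~\cite{BCVW} cancel such invariants by spreading a perturbation over many fundamental domains, and the third stage uses this idea. Their perturbations do not have to respect a prescribed Jacobian. The description of several measures by the law of their likelihood ratios goes back to Blackwell~\cite{Bl}, and Lemma~\ref{lmmequiv} is an elementary local relative of the classification in~\cite{IKM}. Theorem~\ref{thexp} is in the spirit of Calabi's construction of closed transverse forms~\cite{Ca}.

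\subsection{Motivation}
Equation~\eqref{eqmain} is the exact controllability problem for the continuity equation
\[ \frac{\partial\rho}{\partial t}+\dv(\rho X)=0 \]
with a control that is constant in time. It also arises for continuous normalising flows~\cite{CRBD,RZ}, where a target law is sampled by solving an ordinary differential equation from a Gaussian initial condition. Theorem~\ref{thrd} shows that, for $d\geq2$, every smooth positive density can be reached exactly by a smooth field which uses neither time nor any extra variable. In geometry, the result gives a factorisation of arbitrary diffeomorphisms (Corollary~\ref{cor}).

\section{Definitions, Shifts and Clocks}

A \emph{density} is a measure with a smooth positive density in each chart. The Lie derivative of a density is $\Lie_Y\omega=(\dv_\omega Y)\omega$, and $\Lie_{fY}\omega=\Lie_Y(f\omega)$ for a function $f$. In this section $Y$ is a complete smooth field with no non-constant periodic orbits, and $\psi^s=\varphi_Y^s$.

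\begin{Defn}[Shift]
A \emph{shift} is a smooth function $\tau>0$ with $Y\tau<1$, such that
\[ T^{-1}(z)=\psi^{-\tau(z)}(z) \]
defines a diffeomorphism $T$ of $M$.
\end{Defn}

\noindent The differential of $T^{-1}$ is $D\psi^{-s}|_{s=\tau}\circ(I-Y\otimes d\tau)$, and the second factor has determinant $1-Y\tau$. On a closed manifold the last requirement of the definition is therefore automatic: the map is a local diffeomorphism and an increasing bijection of each orbit. The same formula gives, for any density $\omega$,
\begin{equation}\label{eqell}
\ell[\omega,\tau]:=\log\frac{dT_*\omega}{d\omega}=\log(1-Y\tau)-\int_0^{\tau}(\dv_\omega Y)\circ\psi^{-s}\,ds .
\end{equation}

\begin{Defn}[Clock]
Let $D$ be open and backward invariant, that is, $\psi^{-s}D\subset D$ for $s\geq0$. A \emph{clock} for $\tau$ on $D$ is a smooth function $m>0$ on $D$ such that
\begin{equation}\label{eqclock} \int_0^{\tau(z)}m(\psi^{-s}z)\,ds=1\qquad z\in D. \end{equation}
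\end{Defn}

\noindent The function $m$ plays the part of the string measure in~\cite{N2}. Equation~\eqref{eqclock} says that the field $Y/m$ moves $T^{-1}z$ to $z$ in unit time. If $D=M$, then $Y/m$ is complete and its time one map is $T$.

\begin{Lmm}\label{lmmextend}
Suppose that backward orbits are relatively compact. A clock on $D$ extends to a clock on the set of all points whose backward orbit meets $D$.
\end{Lmm}

\paragraph{Proof} The derivative along $Y$ of the integral in~\eqref{eqclock} is $m-(1-Y\tau)\,m\circ T^{-1}$. A clock therefore satisfies the fixed point equation
\begin{equation}\label{eqfix} m=(1-Y\tau)\,m\circ T^{-1}. \end{equation}
The right hand side extends $m$ to the open, backward invariant set $TD\supset D$. On this set the integral is constant along orbits, so it equals $1$. Repetition gives a clock on $\bigcup_nT^nD$. This is the stated set, because $\tau$ is bounded away from $0$ on each backward orbit. \qed

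\begin{Defn}[Modification]
A pair $(\omega',\tau')$, consisting of a density and a shift, is a \emph{modification of $(\omega,\tau)$ in} an open set $B$ if the pairs agree off a compact subset of $B$ and some diffeomorphism $g$, compactly supported in $B$, satisfies
\[ g_*\omega'=\omega,\qquad g_*T'_*\omega'=T_*\omega. \]
\end{Defn}

\noindent The purpose of this definition is the following. Suppose that $T_*\mu_0=\mu_1$, and that finitely many modifications lead from $(\mu_0,\tau)$ to a pair whose shift has a clock $m$ on all of $M$. If $g$ is the composition of the diffeomorphisms involved, then
\begin{equation}\label{eqX} X=g_*(Y/m) \end{equation}
solves~\eqref{eqmain}.

\section{Coordinate Changes for a Pair of Measures}

From here until Section~\ref{secfinal}, except in the statements of the main results, it is assumed that $d\geq2$ and $\mu_0\neq\mu_1$. Then $\ell$ takes both signs. Since $M$ is connected, each of $\{\ell>0\}$ and $\{\ell<0\}$ contains a non-empty open set on which $d\ell\neq0$.

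A \emph{model chart} at $p$ is a chart centred at $p$, together with a matrix $A$ such that $(e^A)_*\mu_0=\mu_1$ near $0$, of one of the following three types. Here $c=\ell(p)$.
\begin{itemize}
\item \emph{Saddle of index $k$}, $1\leq k\leq d-1$. The coordinates are $z=(x,y)\in\R^k\times\R^{d-k}$, and $Az=(-ax,a'y)$ with $a,a'>0$ and $c=ka-(d-k)a'$. Furthermore
\[ \mu_0=e^{x_1+y_1}dz,\qquad \ell=c+(e^a-1)x_1+(e^{-a'}-1)y_1. \]
\item \emph{Sink}. Here $e^{sA}=e^{-as}R_s$, where $a=c/d>0$ and $R_s$ is the anticlockwise rotation through $\pi s/2$ in the $(z_1,z_2)$ plane. Furthermore
\[ \mu_0=e^{z_1}dz,\qquad \ell=c+e^az_2-z_1. \]
\item \emph{Source}. The chart, with the matrix $-A$, is a sink chart for the reversed pair $(\mu_1,\mu_0)$.
\end{itemize}
In saddle and sink charts, the affine functions $\ell$ and $\ell\circ e^A$ have linearly independent differentials.

\begin{Lmm}\label{lmmchart}
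Let $d\ell(p)\neq0$. There is a saddle chart of each index at $p$. There is a sink chart if $\ell(p)>0$, and a source chart if $\ell(p)<0$.
\end{Lmm}

\paragraph{Proof} Take coordinates with $z_1=\ell-c$, write $\mu_0=\rho\,dz$, and replace $z_2$ by $\int_0^{z_2}\rho\,dz_2$. This brings the germ of $(\mu_0,\ell)$ to the form $(dz,c+z_1)$. The same reduction applies to each model, and the parameters of the model can be chosen to give the required value of $c$. \qed

\begin{Lmm}\label{lmmequiv}
\begin{enumerate}
\item Let $(\ell_s)_{0\leq s\leq1}$ be a smooth family of functions without critical points on an open set $B$, all equal off a compact subset of $B$. Then $\ell_1=\ell_0\circ g$ for a diffeomorphism $g$ compactly supported in $B$.
\item Let $B=I\times Q\subset\R\times\R^{d-1}$ be an open box. Let $\omega,\widehat\omega$ be densities which agree off a compact subset of $B$ and satisfy $(z_1)_*(\widehat\omega-\omega)=0$. Then $g_*\widehat\omega=\omega$ for a diffeomorphism $g$ which is compactly supported in $B$ and preserves $z_1$.
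\end{enumerate}
\end{Lmm}

\paragraph{Proof} For the first part, the flow $g_s$ of the time dependent field $-(\partial_s\ell_s)\nabla\ell_s/|\nabla\ell_s|^2$ satisfies $\ell_s\circ g_s=\ell_0$.

For the second, write $\omega=\rho\,dz$ and $\widehat\omega=\widehat\rho\,dz$. The function $\widehat\rho-\rho$ has integral zero on each slice $\{z_1\}\times Q$. The Poincar\'e lemma with compact supports, with $z_1$ as a parameter, gives a compactly supported field $V$, tangent to the slices, with $\dv V=\widehat\rho-\rho$. The flow of $V/((1-s)\widehat\rho+s\rho)$ from $s=0$ to $s=1$ is the required map. \qed

\section{A Function to Order the State Space}

The flow will move mass upwards through the level sets of a function $H$. Every sublevel set must therefore have mass to lose. Set
\[ \Phi(\lambda)=\nu(\{H<\lambda\}). \]
Two standard facts are used. Firstly, a closed connected manifold has a Morse function with exactly one local minimum and one local maximum, for which critical points of index $k$ have value $k$~\cite{Mi}. Secondly, let a manifold be connected and of dimension at least $2$. Its compactly supported diffeomorphisms can move finitely many disjoint closed coordinate balls into any prescribed non-empty open sets. They can also match any two equally numerous finite families of germs of charts at distinct points, up to reflections of the charts. These are consequences of the disc theorem~\cite[Chapter 8]{Hi}.

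\begin{Lmm}\label{lmmH}
Suppose that $M$ is closed, or that $M=\R^d$ and $\{\ell>0\}$ is unbounded. There is a proper Morse function $H\geq0$ with the following properties.
\begin{enumerate}
\item It has exactly one local minimum. If $M=\R^d$ there are no other critical points. If $M$ is closed there is exactly one local maximum, and if $M=S^d$ there are no saddles.
\item Near the minimum, $H=|z|^2$ in a source chart. Near a saddle of index $k$, $H=k-|x|^2+|y|^2$ in a saddle chart. Near the maximum, $H=d-|z|^2$ in a sink chart.
\item Regular level sets are connected.
\item $\Phi(\lambda)>0$ for $0<\lambda<\sup H$.
\end{enumerate}
\end{Lmm}

\paragraph{Proof} \emph{Step 1: the initial choice.} If $M$ is closed, take a Morse function as above, with only two critical points on $S^d$. Consider a level in $(k,k+1)$. If $k=d-1$, it is a sphere. If $k\leq d-2$, the sublevel set is connected and is obtained from a collar of its boundary by attaching handles of index at least $2$. The level set is therefore connected.

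If $M=\R^d$, take $H=|g|^2$, where the diffeomorphism $g$ is chosen as follows to make $\Phi(\lambda)>0$ for large $\lambda$. Choose points $q_j\to\infty$ in $\{\ell>0\}$ which lie in pairwise disjoint open cones $C_j$, $j\geq1$. Choose closed balls $B_j\subset C_j\cap\{\ell>0\}$ with centre $q_j$ and radius at most $1$, and put $\delta_j=-\nu(B_j)>0$. Choose $r_j>|q_j|+1$ such that
\[ r_{j+1}\geq r_j+2,\qquad \nu^+(\{|z|\geq r_j\})<\delta_{j+1}/2 .\]
The union of $B_j$ and the radial segment from $q_j$ to radius $r_j+1$ is $\nu^+$-null. It therefore has a connected open neighbourhood $O_j\subset C_j\cap\{|q_j|-2<|z|<r_j+2\}$ with
\[ \nu^+(O_j)<2^{-j-1}\min_{i\leq j+1}\delta_i. \]
The sets $O_j$ are disjoint and locally finite. Let $g$ act on each $O_j$ by a compactly supported diffeomorphism moving $B_j$ into $\{|z|>r_j\}$, and be the identity elsewhere. For $r_j\leq r\leq r_{j+1}$,
\[ B_{j+1}\subset\{|g|\geq r\}\subset\{|z|\geq r_j\}\cup\bigcup_{i\geq j}O_i. \]
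Hence $\nu(\{|g|\geq r\})<0$, which means $\Phi(r^2)>0$.

\emph{Step 2: the critical points.} By Lemma~\ref{lmmchart} and the disc theorem, composing $H$ with a compactly supported diffeomorphism gives property 2. Since $\ell<0$ at the minimum and $\ell>0$ at the maximum, there are now $0<\lambda_0<\lambda_1<\sup H$ such that $\Phi>0$ on $(0,\lambda_0]\cup[\lambda_1,\sup H)$ and all saddle values lie in $(\lambda_0,\lambda_1)$.

\emph{Step 3: the intermediate levels.} Put $\delta=\min(\Phi(\lambda_0),\Phi(\lambda_1))$ and fix $\lambda_*\in(\lambda_0,\lambda_1)$. Let $G$ be the connected open set obtained by removing the critical points from $\{\lambda_0<H<\lambda_1\}$. Choose finitely many disjoint closed balls, each in $G\cap\{\ell<0\}$ or in $G\cap\{\ell>0\}$, so that the rest of $G$ has $|\nu|$-measure less than $\delta$. Compose $H$ with a diffeomorphism compactly supported in $G$, so that $H<\lambda_*$ on the balls of the first kind and $H>\lambda_*$ on those of the second. Then $\Phi>\Phi(\lambda_0)-\delta\geq0$ on $[\lambda_0,\lambda_*]$, and $\Phi>\Phi(\lambda_1)-\delta\geq0$ on $[\lambda_*,\lambda_1]$. \qed

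\section{Results}

The first theorem concerns an exponential time. Solvability of its linear equation is classical; what is needed later is the control of the orbits. Put $W(\lambda)=\mu_1(\{H>\lambda\})$, so that $\Phi\leq W$. In a model chart at $p$, put
\[ \varrho_p=\int_0^1(e^{sA})_*\mu_0\,ds,\qquad Z_p(z)=\frac{d\varrho_p}{d\mu_1}(z)\,Az. \]

\begin{Th}\label{thexp}
In the situation of Lemma~\ref{lmmH}, there is a smooth complete field $Z$ such that
\begin{equation}\label{eqZ} \Lie_Z\mu_1=\mu_0-\mu_1, \end{equation}
$Z=Z_p$ near each critical point $p$ of $H$, and $ZH>0$ at all other points. If $M=\R^d$, then $ZH=\Phi(H)/|W'(H)|$ off a compact set. The flow of $Z$, started with law $\mu_0$, has law $\mu_1$ at an independent exponential time of mean $1$.
\end{Th}

\noindent The next two theorems are the main results.

\begin{Th}\label{thclosed}
Let $M$ be a closed connected manifold and let $\mu_0,\mu_1$ be probability measures with smooth positive densities. There is a smooth vector field $X$ on $M$ such that $(\varphi_X^1)_*\mu_0=\mu_1$.
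\end{Th}

\begin{Th}\label{thrd}
Let $d\geq2$ and let $\mu_0,\mu_1$ be probability measures on $\R^d$ with smooth positive densities. There is a smooth complete vector field $X$ such that $(\varphi_X^1)_*\mu_0=\mu_1$. If $\mu_0=\mu_1$ off a compact set, then $X$ may be chosen with compact support.
\end{Th}

\begin{Cor}\label{cor}
Let $\omega$ be a density on a closed connected manifold.
\begin{enumerate}
\item Every smooth $f>0$ with $\int f\omega=\int\omega$ is the Jacobian, with respect to $\omega$, of the time one map of a smooth autonomous field.
\item Every diffeomorphism $F$ has the form $F=\varphi^1_X\circ S$, where $X$ is a smooth autonomous field and $S$ preserves $\omega$.
\end{enumerate}
\end{Cor}

\noindent The corollary is Theorem~\ref{thclosed} applied, after normalisation, to $(f\omega,\omega)$ and to $(\omega,F_*\omega)$.

\section{Stopping at an Independent Exponential Time}

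\paragraph{Proof of Theorem~\ref{thexp}} Near a critical point $p$,
\[ \Lie_{Z_p}\mu_1=\Lie_{Az}\varrho_p=-\int_0^1\frac{d}{ds}(e^{sA})_*\mu_0\,ds=\nu. \]
For a field $V$, call $\Phi_V(\lambda)=\int_{\{H<\lambda\}}\Lie_V\mu_1$ its \emph{flux}. By the divergence theorem, at regular values $\Phi_V$ is the density of $H_*((VH)\mu_1)$. It then depends only on the values of $V$ on the level set.

\emph{Near a critical level.} For each critical value $k$, a field $V_k$ is needed on a slab $\{|H-k|<\epsilon\}$. It must solve~\eqref{eqZ}, equal $Z_p$ near the critical points, increase $H$ elsewhere, and have flux $\Phi$. At the minimum and maximum, $Z_p$ itself will do.

At a saddle value, start from any field $V$ which equals $Z_p$ near the critical points and has $VH>0$ elsewhere. Let $\eta$ be a cut-off function with values in $[0,1]$, equal to $1$ near the critical points of level $k$, supported within distance $r$ of them, and with $|\nabla\eta|\leq C/r$. As $V$ vanishes at those points, $\Phi_{\eta V}(k)\to0$ when $r\to0$. Also $\Phi_{(1-\eta)V}(k)>0$. Since $\Phi(k)>0$, there are $r,\kappa>0$ for which $V'=(\eta+\kappa(1-\eta))V$ has flux $\Phi(k)$ at $k$.

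The equation $\Lie_{fV'}\mu_1=\nu$ is a linear ordinary differential equation for $f$ along $V'$. Near each regular point of $\{H=k\}$ it has a unique solution with $f=1$ on the level set. Near the critical points $f\equiv1$ is a solution. By uniqueness these germs fit together, giving a positive solution on a slab. Take $V_k=fV'$. Its flux at $k$ is still $\Phi(k)$, so by~\eqref{eqZ} its flux is $\Phi$ throughout the slab.

\emph{Gluing.} Fix a Riemannian metric. On the regular levels, the field
\[ V_{\rm reg}=\frac{\Phi(H)}{|W'(H)|}\frac{\nabla H}{|\nabla H|^2} \]
increases $H$ and has flux $\Phi$. Combine $V_{\rm reg}$ and the $V_k$ using a partition of unity which depends only on $H$. The result $\widehat Z$ has flux $\Phi$, increases $H$ off the critical points, and equals $V_k$ near level $k$. Consequently $\nu-\Lie_{\widehat Z}\mu_1$ vanishes near the critical levels, and its image under $H$ is zero.

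Over an interval of regular values, $M$ is the product of the interval and a closed connected manifold $\Sigma$. Solving Poisson's equation on $\Sigma$ for each level gives a smooth field $V''$, tangent to the levels and zero near the critical levels, with $\Lie_{V''}\mu_1=\nu-\Lie_{\widehat Z}\mu_1$. Set $Z=\widehat Z+V''$.

\emph{Completeness and the law.} Backward orbits stay in compact sublevel sets. On $\R^d$, off a compact set, $Z(W\circ H)=-\Phi\circ H\geq-W\circ H$, so forward orbits cannot escape in finite time. Finally,~\eqref{eqZ} gives
\[ \frac d{dt}\left(e^{-t}(\varphi^t_Z)_*\mu_1\right)=-e^{-t}(\varphi^t_Z)_*\mu_0, \]
and integration yields $\mu_1=\int_0^\infty e^{-t}(\varphi_Z^t)_*\mu_0\,dt$. \qed\vspace{3mm}

\noindent The following addition is used only to obtain compact support in Theorem~\ref{thrd}.

\begin{Lmm}\label{lmmslow}
Let $M=S^d$ and suppose that $\mu_0=\mu_1$ on a neighbourhood $O$ of a point $q$. Then $Z$ may be chosen so that $\varphi_Z^t(q)\in O$ for $|t|\leq3$.
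\end{Lmm}

\paragraph{Proof} The value $H(q)$ is regular, since $\ell\neq0$ at both critical points. Let $Z^1$ be given by Theorem~\ref{thexp}. On the level set through $q$, choose a smooth $f\geq0$ which vanishes near $q$, has all its zeros in $O$, and gives $fZ^1$ the flux $\Phi(H(q))$. Extend $f$ to a slab by solving $\Lie_{fZ^1}\mu_1=\nu$. This equation is homogeneous in $O$, so on a thin slab $f\geq0$, and $f=0$ near $q$.

Repeat the gluing with $fZ^1$ as one more of the fields $V_k$. The result $Z^0$ solves~\eqref{eqZ}, has the prescribed germs, satisfies $Z^0H\geq0$ and vanishes near $q$. For small $\epsilon>0$, take $Z=(1-\epsilon)Z^0+\epsilon Z^1$. \qed

\section{Deterministic Time in the Absence of Saddles and Sinks}\label{secnosink}

Choose a density $\varrho$ which equals $\varrho_p$ near each critical point $p$, and equals $\mu_1$ outside small neighbourhoods of these points. From now on,
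\[ Y=\frac{d\mu_1}{d\varrho}\,Z,\qquad\psi^s=\varphi^s_Y. \]
The field $Y$ is complete, $Y=Az$ near the critical points, $YH>0$ elsewhere, and $\Lie_Y\varrho=\mu_0-\mu_1$. Every backward orbit converges to a critical point.

\begin{Lmm}\label{lmmshift}
There is a shift $\tau$ such that $T_*\mu_0=\mu_1$ and, at every point $z$,
\begin{equation}\label{eqtau} \varrho(z)=\int_0^{\tau(z)}(\psi^s_*\mu_0)(z)\,ds. \end{equation}
In particular, $\tau=1$ near each critical point.
\end{Lmm}

\paragraph{Proof} This is Moser's construction. Put $\mu_t=(1-t)\mu_0+t\mu_1$ and $v_t=(d\varrho/d\mu_t)Y$. Then $\partial_t\mu_t+\Lie_{v_t}\mu_t=0$.

The flow of $v_t$ exists on $[0,1]$ in both directions. Only forward escape on $\R^d$ has to be excluded. There $\mu_t\geq t\mu_1$, so off a compact set $v_t(W\circ H)\geq-t^{-1}W\circ H$. Thus $t\,W(H(z_t))$ is non-decreasing along trajectories there, and escape is impossible. The map $T$ from time $0$ to time $1$ is therefore a diffeomorphism with $T_*\mu_0=\mu_1$.

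The trajectory ending at $z$ has the form $z_t=\psi^{-\sigma_t}z$, where $\sigma_1=0$ and $\dot\sigma_t=-(d\varrho/d\mu_t)(z_t)$. Set $\tau=\sigma_0>0$. Each map $z\mapsto z_t$ is a diffeomorphism, so $1-Y\sigma_t$ never vanishes. It equals $1$ at $t=1$, hence $Y\tau<1$.

Write $\omega[s]=(\psi^s_*\omega)(z)$ for a density $\omega$. Then $\frac d{ds}\varrho[s]=\mu_1[s]-\mu_0[s]$ and $\dot\sigma_t=-\varrho[\sigma_t]/\mu_t[\sigma_t]$. It follows that $\int_0^{\sigma_t}\mu_0[s]\,ds+t\varrho[\sigma_t]$ is constant in $t$. Comparing $t=0$ and $t=1$ gives~\eqref{eqtau}. \qed

\paragraph{Proof of Theorem~\ref{thrd} when $\nu$ does not have compact support} Exchanging $\mu_0$ and $\mu_1$ corresponds to replacing $X$ by $-X$, so it may be assumed that $\{\ell>0\}$ is unbounded. The constant $m=1$ is a clock on a small ball about the source. Every backward orbit enters this ball, so Lemma~\ref{lmmextend} extends $m$ to $\R^d$. The field $X=Y/m$ is complete and has time one map $T$. \qed

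\section{Introducing Saddles and Sinks: Preliminary Results}

In this section and the next, $M$ is closed and $p$ is a saddle or the sink. The pair $(\omega,\tau)$ consists of a density and a shift which equal $(\mu_0,1)$ near $p$. Let $B$ be an open rectangular box about $p$ in the model chart, with one pair of faces parallel to the level sets of $\ell$. It is taken so small that all the model formulae, together with $\omega=\mu_0$ and $\tau=1$, hold on $\psi^{[-3,3]}B$. In particular, $T=e^A$ and $\ell[\omega,\tau]=\ell$ on $B$.

The first lemma turns an approximate solution into an exact one without changing the shift.

\begin{Lmm}\label{lmmabsorb}
There are an open neighbourhood $B'\subset B$ of $p$ and a $\delta>0$ with the following property. Let $\omega'$ be a density and $\tau'$ a shift, and put $\ell'=\ell[\omega',\tau']$. Suppose that $(\omega',\tau',\ell')=(\omega,\tau,\ell[\omega,\tau])$ off a compact subset of $B'$, and that
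\begin{enumerate}
\item[(i)] on $B'$, $\ell'=\ell\circ g$ for a diffeomorphism $g$ compactly supported in $B'$;
\item[(ii)] the signed measure $\ell'_*(\omega'|_{B'})-\ell_*(\omega|_{B'})$ has a Lebesgue density $\Delta$ with $|\Delta|\leq\delta$.
\end{enumerate}
Then there is a density $\omega''$ such that $(\omega'',\tau')$ is a modification of $(\omega,\tau)$ in $B$.
\end{Lmm}

\paragraph{Note} Suppose that $\partial_1\ell\neq0$ for some linear coordinate $z_1$, and write $\omega=\rho\,dz$, $\omega'=\rho'dz$. If $|\rho'-\rho|$, $|\ell'-\ell|$ and $|\partial_1(\ell'-\ell)|$ are at most $\epsilon$, with $\epsilon$ small, then (i) follows from Lemma~\ref{lmmequiv} by linear interpolation. Furthermore,
\begin{equation}\label{eqDelta}
\Delta(s)=\int\left(\frac{\rho'}{|\partial_1\ell'|}\Big|_{\ell'=s}-\frac{\rho}{|\partial_1\ell|}\Big|_{\ell=s}\right)dz_2\cdots dz_d=O(\epsilon).
\end{equation}
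No bound on the other derivatives of $\ell'$ is required.

\paragraph{Proof of Lemma~\ref{lmmabsorb}} \emph{Step 1: the sets.} The functions $\alpha=\ell$ and $\gamma=\ell+\ell\circ e^A$ are part of an affine coordinate system $(\alpha,\gamma,w)$, with $w\in\R^{d-2}$. Take a point $q\neq p$ close to $p$ with $\ell(q)=\ell(p)$. Since $Tq\neq q$, there is a small open box $U=I\times U_1$ about $q$ in these coordinates such that $U$ and $TU$ have disjoint closures in $B\setminus\{p\}$. Here $I$ is the range of $\alpha$, an interval containing $\ell(p)$.

Choose a neighbourhood $B''\subset B$ of $p$, disjoint from $U\cup TU$, with $\ell(B'')\subset I$. Fix a smooth non-negative measure $\varpi$ of mass $1$ such that $\supp\varpi\cup T(\supp\varpi)$ is a compact subset of $B''\setminus\{p\}$. Let $B'\subset B''$ be a neighbourhood of $p$ disjoint from this compact set.

\emph{Step 2: the total mass.} By (ii), $\epsilon=(\omega'-\omega)(M)$ is $O(\delta)$. Replace $\omega'$ by $\omega'-\epsilon\varpi$. This changes $\omega'$ and $\ell'$ by $O(\delta)$ in $C^1$, on a fixed compact set disjoint from $B'$. By the Note, (i) and (ii) now hold with $B''$ and $C\delta$ in place of $B'$ and $\delta$, and $\omega'(M)=\omega(M)$.

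Since $\Delta(s)\,ds=\ell_*(g_*\omega'-\omega)$, the function $\Delta$ is smooth and has compact support in $I$. The masses of $\omega'$, $\omega$, $T'_*\omega'$ and $T_*\omega$ are all equal, so $\int\Delta(s)\,ds=\int e^s\Delta(s)\,ds=0$. Therefore
\[ \Gamma(\alpha)=\int_{-\infty}^\alpha(1-e^{s-\alpha})\Delta(s)\,ds \]
has compact support in $I$. It satisfies $\Gamma''+\Gamma'=\Delta$ and $\|\Gamma\|_{C^2}=O(\delta)$.

\emph{Step 3: the distribution.} On $U$ write $T_*\omega=n\,d\alpha\,d\gamma\,dw$. There
\[ \omega=e^{-\alpha}T_*\omega,\qquad T^*\omega=e^{-\gamma}T_*\omega. \]
Fix $\kappa\in C_c^\infty(U_1)$ with integral $1$, and set
\[ K=-e^{\alpha-\gamma}\Gamma(\alpha)\kappa(\gamma,w),\qquad \widetilde n=n+\partial_\alpha\left(e^\gamma(\partial_\alpha+\partial_\gamma)K\right). \]
For small $\delta$, $\widetilde n>0$. Define a function $\widetilde\alpha$ on $U$ by
\[ \int_{\inf I}^{\widetilde\alpha}\widetilde n(s,\gamma,w)\,ds=\int_{\inf I}^{\alpha}n(s,\gamma,w)\,ds. \]
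It is smooth, equals $\alpha$ off a compact subset of $U$, and has $\partial_\alpha\widetilde\alpha>0$. The map $(\widetilde\alpha,\gamma,w)$ sends $T_*\omega|_U$ to $\widetilde n\,d\alpha\,d\gamma\,dw$.

Let $\omega''=e^{-\widetilde\alpha}T_*\omega$ on $U$ and $\omega''=\omega'$ elsewhere. Then $\ell''=\ell[\omega'',\tau']$ differs from $\ell'$ only in $U\cup TU$, and on $U$,
\[ \ell''=\widetilde\alpha,\qquad \ell''\circ T=\gamma-\widetilde\alpha. \]
For a smooth function $F$, it follows that
\[ \int F(\ell'')\,\omega''-\int F(\ell')\,\omega'=\int_U\left(e^{-\alpha}F(\alpha)+e^{-\gamma}F(\gamma-\alpha)\right)(\widetilde n-n)\,d\alpha\,d\gamma\,dw. \]
Integrate by parts twice. The second term contributes nothing, because $\partial_\alpha+\partial_\gamma$ annihilates functions of $\gamma-\alpha$. The first contributes
\[ \int_Ue^{\gamma-\alpha}(F''-F')(\alpha)\,K=-\int(F''-F')\Gamma=-\int F\Delta. \]
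Thus $\ell''_*(\omega''|_B)=\ell_*(\omega|_B)$.

\emph{Step 4: the coordinate change.} The linear interpolations from $\alpha$ to $\widetilde\alpha$, and from $\gamma-\alpha$ to $\gamma-\widetilde\alpha$, have non-zero $\alpha$-derivative. Apply the first part of Lemma~\ref{lmmequiv} in $U$ and in $TU$, and use (i) in $B''$. This gives $\ell''=\ell\circ g_1$ on $B$, with $g_1$ compactly supported in $B$. By Step 3, $\ell_*((g_1)_*\omega''-\omega)=0$. The second part of Lemma~\ref{lmmequiv} gives $g_2$, preserving $\ell$, with $(g_2g_1)_*\omega''=\omega$. The map $g_2g_1$ then also sends $T'_*\omega''=e^{\ell''}\omega''$ to $T_*\omega$. \qed\vspace{3mm}

The second lemma uses \emph{cylinder coordinates}. At a saddle these are $(u,\theta,y)$, with $x=e^{-u}\theta$ and $|\theta|=1$. At the sink they are $(u,\theta)$, with $z=e^{-u}\theta$ and $|\theta|=1$. The respective flows are
\[ \psi^s(u,\theta,y)=(u+as,\theta,e^{a's}y),\qquad \psi^s(u,\theta)=(u+as,R_s\theta). \]
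Let $G\subset B$ be $\{0<|x|\leq2r,\ |y|\leq2r\}$ or $\{0<|z|\leq2r\}$ respectively. The notation $O_*(\epsilon)$ means that a function and each of its derivatives in cylinder coordinates are bounded by a multiple of $\epsilon$, with constants independent of the parameter $N$.

\begin{Lmm}\label{lmminterp}
Let $m$ be a clock for $\tau$ on a set containing $G$. Let $\chi_N$ take values in $[0,1]$ and satisfy $\chi_N=O_*(1)$ and $Y\chi_N=O_*(1/N)$ on $\psi^{[-2,0]}G$. Put $m_N=(1-\chi_N)m+\chi_N$. For large $N$, the equation
\[ \int_0^{\tau_N(z)}m_N(\psi^{-s}z)\,ds=1 \]
defines a smooth function $\tau_N=1+O_*(1/N)$ on $G$. If $Y\chi_N=0$ on $\psi^{[-1,0]}z$, then $\tau_N(z)=1$.
\end{Lmm}

\paragraph{Proof} By~\eqref{eqfix}, $m=m\circ\psi^{-1}$ on $G$. Each point of $G$ is carried by some $\psi^{-j}$, $j\geq0$, into a fixed compact subset of the domain of $m$. The maps $\psi^{-j}$ have uniformly bounded derivatives in cylinder coordinates. Hence $m$, $1/m$, $m_N$ and $1/m_N$ are $O_*(1)$.

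Since $\int_0^1(1-m(\psi^{-s}z))\,ds=0$,
\[ E(z):=\int_0^1m_N(\psi^{-s}z)\,ds-1=\int_0^1\left(\chi_N(\psi^{-s}z)-\chi_N(z)\right)\left(1-m(\psi^{-s}z)\right)ds. \]
Thus $E=O_*(1/N)$, and $E(z)=0$ if $Y\chi_N=0$ on $\psi^{[-1,0]}z$. The equation for $\tau_N$ is $\int_1^{\tau_N}m_N\circ\psi^{-s}\,ds=-E$, and the assertions follow by implicit differentiation. \qed

\section{Continuing the Clock through the Critical Points}

\subsection{Saddles}

At a saddle, $\ell$ varies in an expanding direction, and the interpolation error has a small derivative in that direction.

\begin{Lmm}\label{lmmsaddle}
Let $1\leq k\leq d-1$. Suppose that $(\omega,\tau)=(\mu_0,1)$ near the saddles of level $k$, and that $\tau$ has a clock on $\{H<k\}$. After modifications in arbitrarily small neighbourhoods of these saddles, the shift has a clock on $\{H<k+1\}$.
\end{Lmm}

\paragraph{Proof} The construction is made at every saddle $p$ of level $k$, with the same $r$ and $N$. Choose $r<1$ so that $\{|x|\leq2r,|y|\leq2r\}$ lies in the set $B'$ of Lemma~\ref{lmmabsorb}. By Lemma~\ref{lmmextend}, the given clock $m$ extends to a set containing $G$.

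Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Apply Lemma~\ref{lmminterp} with $\chi_N=\chi(u/N)$. Both $m_N$ and $\tau_N$ equal $1$ near $\{x=0\}$, so they extend smoothly across it. Also $\tau_N=1$ for $|x|\geq e^{-N}$. Let $\eta(y)$ be a cut-off function, equal to $1$ for $|y|\leq r$ and supported in $\{|y|<2r\}$. Set
\[ \tau'=\tau+\eta(y)(\tau_N-1), \]
the last term being extended by zero. For large $N$ this is a shift.

By~\eqref{eqell}, $\ell[\omega,\tau']-\ell=O_*(1/N)$ on $G$. In particular, this difference and its $y_1$-derivative are $O(1/N)$. Since $\partial_{y_1}\ell$ is a non-zero constant, the Note shows that $(\omega,\tau')$ satisfies the hypotheses of Lemma~\ref{lmmabsorb} for large $N$. There is therefore a modification with shift $\tau'$.

Consider
\[ D=\{H<k-r^2\}\cup\bigcup_p\{|x|<2r,\ |y|<r\}. \]
This set is backward invariant, since a backward orbit can leave one of the boxes only through $|x|=2r$, where $H<k-3r^2$. Define $m'=m$ on the first set and $m'=m_N$ on the boxes. On the overlaps $|x|>r$, so the definitions agree once $e^{-N}<r$. As $\tau'=\tau$ on the first set and $\tau'=\tau_N$ on the boxes, $m'$ is a clock for $\tau'$ on $D$.

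The backward orbit of any point of $\{H<k+1\}$ converges to a critical point of level at most $k$, so it meets $D$. Lemma~\ref{lmmextend} completes the proof. \qed

\subsection{The Sink}

At the sink every direction contracts. The gradient of $\ell$ in cylinder coordinates decays like $e^{-u}$, so an interpolation error of order $1/N$ could create critical points. The density is therefore first changed so that the gradient keeps a fixed size on a long part of the cylinder, away from two poles. The rotation in the model allows the interpolation to avoid these poles.

\begin{Lmm}\label{lmmsink}
Let $p$ be the sink, and suppose that $(\omega,\tau)=(\mu_0,1)$ near $p$. Let $m$ be a clock on a set $D$ containing a punctured neighbourhood of $p$. Then there is a modification in an arbitrarily small neighbourhood of $p$ whose shift has a clock on $D\cup\{p\}$. This clock equals $m$ outside that neighbourhood.
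\end{Lmm}

\paragraph{Proof} Let $B'$ and $\delta$ be as in Lemma~\ref{lmmabsorb}, and take $G\subset B'$. Two large parameters are used: first $u_0>0$, with $G_0=\{u>u_0\}\subset G$, and then $N$.

\emph{Step 1: a new density.} Put $\epsilon=e^{-u_0}/4$. Let $b_1$ be a smooth non-increasing function which equals $e^{-u}$ for $u\leq u_0$ and for all sufficiently large $u$, and equals $2\epsilon$ on $[u_0+1,u_0+4N]$. Set $b=(b_1+e^{-u})/2$. Then
\begin{equation}\label{eqb} b\geq\tfrac12e^{-u},\qquad -b'\geq\tfrac12e^{-u},\qquad b\leq1\ \mbox{ for }u\geq u_0. \end{equation}
Let $\omega'=e^{b(u)\theta_1}dz$ on $G_0$, and $\omega'=\omega$ elsewhere. It equals $\omega$ near $p$, so it is a density. On $B$,
\[ \ell_b:=\ell[\omega',\tau]=c+b(u-a)\theta_2-b(u)\theta_1=c+\langle v(u),\theta\rangle, \]
where $v(u)=(-b(u),b(u-a),0,\ldots,0)$. By~\eqref{eqb},
\begin{equation}\label{eqv} |v|\geq\tfrac12e^{-u},\qquad -\frac{d}{du}|v|\geq\tfrac12e^{-u}. \end{equation}
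The $\theta$-gradient of $\ell_b$ vanishes only at $\theta=\pm v/|v|$, and there $\partial_u\ell_b=\pm\frac d{du}|v|\neq0$. So $\ell_b$ has no critical points. The same holds for every convex combination of $b$ and $e^{-u}$, since these also satisfy~\eqref{eqb}. By Lemma~\ref{lmmequiv}, $\ell_b$ satisfies condition (i) of Lemma~\ref{lmmabsorb}.

Next, with $C$ independent of $u_0$ and $N$,
\begin{equation}\label{eqdens} (\ell_b)_*(\omega'|_{G_0})\ \mbox{ has density at most }\ Ce^{-(d-1)u_0}. \end{equation}
Indeed, $\omega'\leq e\cdot e^{-d\,u}\,du\,d\theta$ on $G_0$, and by rotating each sphere $\ell_b-c$ may be replaced by $|v(u)|\theta_1$. On $\{|\theta_1|\leq\frac12\}$, fix $u$ and take the image of $d\theta$. By~\eqref{eqv} its density is at most $Ce^u$, and integration against $e^{-d\,u}du$ gives the bound. On $\{|\theta_1|>\frac12\}$, fix $\theta$. The map $u\mapsto|v(u)|\theta_1$ is monotone with derivative at least $e^{-u}/4$ in absolute value, which again gives the bound.

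The estimate~\eqref{eqdens} also holds for $b=e^{-u}$, that is, for $\ell_*(\omega|_{G_0})$. Fix $u_0$ so that $Ce^{-(d-1)u_0}\leq\delta/3$.

\emph{Step 2: interpolation of the clock.} Let $\zeta\geq0$ be a smooth function of $\theta_2$, supported in $\{|\theta_2|\leq\frac1{10}\}$ and positive at $\theta_2=0$. Let $\beta\geq0$ be a non-zero smooth function supported in $(2,3)$. Using the linear flow on the whole cylinder, define
\[ w_N=\zeta(\theta_2)\,\beta\left(\frac{u-u_0}N\right),\qquad S_N=\int_{-\infty}^\infty w_N\circ\psi^s\,ds,\qquad\chi_N=\frac1{S_N}\int_{-\infty}^0w_N\circ\psi^s\,ds. \]
Every orbit meets $\{\theta_2=0\}$ in every time interval of length $2$. By compactness of the sphere, $S_N\geq c_1N$ for some $c_1>0$ and all large $N$. The flow acts by isometries of the cylinder, so both integrals are $O_*(N)$. Hence $\chi_N=O_*(1)$ and, since $YS_N=0$,
\[ Y\chi_N=w_N/S_N=O_*(1/N). \]
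Also $\chi_N=0$ for $u\leq u_0+2N$, and $\chi_N=1$ for $u\geq u_0+3N$.

Apply Lemma~\ref{lmminterp}. Let $(m',\tau')$ be $(m_N,\tau_N)$ on $G$, $(1,1)$ at $p$, and $(m,\tau)$ elsewhere. For large $N$, $\tau'$ is a shift and $m'$ is a clock for it on $D\cup\{p\}$.

\emph{Step 3: the error.} Put $\xi=(\theta_2-\theta_1)/\sqrt2$. If $|\theta_2|\leq\frac1{10}$ and $0\leq s\leq1$, then
\[ |\xi(R_s\theta)|\leq\left|\sin\left(\frac{\pi s}2-\frac\pi4\right)\right|+\frac1{10}<\frac9{10}. \]
By the last assertion of Lemma~\ref{lmminterp}, $\tau'-\tau$ is therefore supported in the interior of
\[ G_1=\{u_0+2N\leq u\leq u_0+3N+a,\ |\xi|\leq\tfrac9{10}\}. \]
The same is true of $\ell'-\ell_b$, where $\ell'=\ell[\omega',\tau']$. On $\psi^{[-2,0]}G_1$, for large $N$, $b=\epsilon+e^{-u}/2$. Equation~\eqref{eqell} then gives
\[ \ell_b=c+\sqrt2\,\epsilon\,\xi+O_*(1/N),\qquad \ell'=\ell_b+O_*(1/N)\qquad\mbox{on }G_1. \]
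Differentiate with respect to $\xi$ along the meridians joining the poles $\xi=\pm1$. For large $N$, every convex combination of $\ell_b$ and $\ell'$ has derivative at least $\epsilon$ on $G_1$. By Lemma~\ref{lmmequiv} and Step 1, $\ell'$ satisfies condition (i).

Integration along the same meridians shows that $\ell'_*(\omega'|_{G_1})$ has density at most $C\epsilon^{-1}e^{-2dN}$, which is less than $\delta/3$ for large $N$. Since
\[ \ell'_*(\omega'|_{G_0})\leq(\ell_b)_*(\omega'|_{G_0})+\ell'_*(\omega'|_{G_1}), \]
condition (ii) follows from~\eqref{eqdens}. Lemma~\ref{lmmabsorb} now gives a modification with shift $\tau'$. \qed

\section{Proofs of Theorems~\ref{thclosed} and~\ref{thrd}}\label{secfinal}

If $\mu_0=\mu_1$, take $X=0$. Assume from now on that $\mu_0\neq\mu_1$.

\subsection{Proof of Theorem~\ref{thclosed}}

Let $d\geq2$. Start with $(\mu_0,\tau)$, where $\tau$ is given by Lemma~\ref{lmmshift}. The constant $1$ is a clock near the source, and by Lemma~\ref{lmmextend} it extends to $\{H<1\}$. Apply Lemma~\ref{lmmsaddle} successively for $k=1,\ldots,d-1$. Each modification leaves the data near the other critical points unchanged. The result is a clock on $\{H<d\}$, which is the complement of the sink. Lemma~\ref{lmmsink} then gives a clock on $M$, and~\eqref{eqX} is the required field.

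Let $d=1$, so that $M=\R/\mathbb Z$. The distribution function $F_i$ of $\mu_i$ is a diffeomorphism of the circle. For each $s$, the map $T_s=F_1^{-1}\circ(F_0+s)$ sends $\mu_0$ to $\mu_1$. The rotation number of its lift is continuous in $s$ and increases by $1$ when $s$ does. It is therefore a Diophantine number $\vartheta$ for some $s$. The theorem of Herman and Yoccoz~\cite{He,Yo} states that an orientation preserving $C^\infty$ diffeomorphism of the circle with Diophantine rotation number is $C^\infty$ conjugate to the rotation. Thus $T_s(g(x))=g(x+\vartheta)$ for a smooth diffeomorphism $g$, and $X=g_*(\vartheta\,\partial_x)$ solves~\eqref{eqmain}. \qed

\subsection{Proof of Theorem~\ref{thrd}}

By Section~\ref{secnosink}, only the case where $\nu$ has compact support remains. By the theorem of Greene and Shiohama~\cite{GS}, any two densities on $\R^d$ with the same finite mass are related by a diffeomorphism. So $\R^d$ may be identified with $S^d\setminus\{q\}$ in such a way that $\mu_0$ becomes the uniform law. Then $\mu_1$ is also a density on $S^d$, and $\mu_1=\mu_0$ on a small neighbourhood $O$ of $q$. It is enough to find a solution on $S^d$ which vanishes near $q$.

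\emph{A solution which preserves volume near $q$.} Take $H$ without saddles and $Z$ as in Lemma~\ref{lmmslow}, and choose $\varrho=\mu_1$ on $O$. Then $Y$ preserves $\mu_0$ on $O$. Let $\Sigma$ be a small open disc about $q$ in its level set, with $\psi^{[-3,3]}\Sigma\subset O$. By~\eqref{eqtau}, $\tau=1$ on $\psi^{[-2,3]}\Sigma$.

The tube $\psi^\R\Sigma$ is diffeomorphic to $\R\times\Sigma$, and $T$ moves each of its lines strictly forwards. The restriction of $Y$ to $\psi^{(-2,2)}\Sigma$ therefore extends to a $T$-invariant field $Y/m_1$ on the tube, whose time one map is $T$. So $m_1$ is a clock on the tube, equal to $1$ on $\psi^{(-2,2)}\Sigma$.

Let $m_0$ be the clock on the complement of the sink obtained from the source by Lemma~\ref{lmmextend}. Let $\kappa\in C_c^\infty(\Sigma)$ take values in $[0,1]$ and equal $1$ near $q$. Extend it to be constant along orbits and zero off the tube. Since~\eqref{eqclock} is linear in $m$ on each orbit,
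\[ m=\kappa m_1+(1-\kappa)m_0 \]
is a clock on the complement of the two critical points.

Apply Lemma~\ref{lmmsink} at the sink. Then reverse time, replacing $(Y,T,\omega)$ by $(-Y,T^{-1},T_*\omega)$. The same function remains a clock, and the source chart becomes a sink chart. Apply Lemma~\ref{lmmsink} there, and reverse time again. Both modifications can be made away from $O$. This gives a smooth solution $X$ of~\eqref{eqmain} on $S^d$, and a ball $O'$ about $q$, such that on
\[ O''=\varphi_X^{[-1,1]}O' \]
the measures $\mu_0$ and $\mu_1$ coincide and $X$ has zero divergence with respect to them.

\emph{Stopping the flow near $q$.} Regard $\mu_0$ as a volume form. On $O'$ the closed form $\iota_X\mu_0$ equals $d\sigma$ for some form $\sigma$. Let $\eta$ be a cut-off function with compact support $K\subset O'$, equal to $1$ near $q$. Define $X'$ by
\[ \iota_{X'}\mu_0=\iota_X\mu_0-d(\eta\sigma). \]
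Then $X'$ vanishes near $q$, equals $X$ off $K$, and has zero divergence on $O''$.

It remains to check that $(\varphi^1_{X'})^*\mu_1=\mu_0$ at every point $z$. If the $X'$-trajectory of $z$ avoids $K$ during $[0,1]$, then $\varphi^1_{X'}=\varphi^1_X$ near $z$, and the identity holds. Otherwise, each point of this trajectory either lies in $K$ or is joined to $K$ by an arc of $X$ of duration at most $1$. The trajectory then stays in $O''$, where $\mu_0=\mu_1$ and the divergence is zero, so the identity holds again. \qed

\section{Conclusion and Further Study}

The time dependence in Moser's theorem can be removed, with no loss of smoothness, on every closed connected manifold and on $\R^d$ for $d\geq2$. On the line it cannot, because the transport map is unique. In higher dimensions there is enough freedom to bend the orbits near the critical points until the clock becomes smooth.

The argument does not give regularity up to the boundary for a manifold with boundary, nor does it cover all open manifolds. In both settings the method may need zeros of the field at places where $d\ell=0$, and Lemma~\ref{lmmabsorb} is not available there. It also gives no bound on $X$ in terms of the marginals. It would be of interest to know whether $X$ can be chosen to depend continuously on $(\mu_0,\mu_1)$, and whether real analytic marginals admit a real analytic field.

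\begin{thebibliography}{99}
\bibitem{Bl} D. Blackwell, Comparison of experiments, \emph{Proc. Second Berkeley Symp. Math. Statist. Probab.} (1951), 93--102.
\bibitem{BCVW} C. Bonatti, S. Crovisier, G. Vago and A. Wilkinson, Local density of diffeomorphisms with large centralizers, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 41 (2008), 925--954.
\bibitem{Ca} E. Calabi, An intrinsic characterization of harmonic one-forms, in \emph{Global Analysis (Papers in Honor of K. Kodaira)}, Univ. Tokyo Press (1969), 101--117.
\bibitem{CRBD} R. T. Q. Chen, Y. Rubanova, J. Bettencourt and D. Duvenaud, Neural ordinary differential equations, \emph{Adv. Neural Inf. Process. Syst.} 31 (2018).
\bibitem{CHO} A. M. G. Cox, D. Hobson and J. Ob\l\'oj, Time-homogeneous diffusions with a given marginal at a random time, \emph{ESAIM Probab. Stat.} 15 (2011), S11--S24.
\bibitem{DM} B. Dacorogna and J. Moser, On a partial differential equation involving the Jacobian determinant, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 7 (1990), 1--26.
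\bibitem{DF} N. De Nitti and X. Fern\'andez-Real, Optimal transport of measures via autonomous vector fields, arXiv preprint (2024).
\bibitem{EHJT} E. Ekstr\"om, D. Hobson, S. Janson and J. Tysk, Can time-homogeneous diffusions produce any distribution?, \emph{Probab. Theory Related Fields} 155 (2013), 493--520.
\bibitem{GS} R. E. Greene and K. Shiohama, Diffeomorphisms and volume-preserving embeddings of noncompact manifolds, \emph{Trans. Amer. Math. Soc.} 255 (1979), 403--414.
\bibitem{He} M. R. Herman, Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations, \emph{Publ. Math. IH\'ES} 49 (1979), 5--233.
\bibitem{Hi} M. W. Hirsch, \emph{Differential Topology}, Springer (1976).
\bibitem{IKM} A. Izosimov, B. Khesin and M. Mousavi, Coadjoint orbits of symplectic diffeomorphisms of surfaces and ideal hydrodynamics, \emph{Ann. Inst. Fourier} 66 (2016), 2385--2433.
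\bibitem{Ko} N. Kopell, Commuting diffeomorphisms, \emph{Proc. Sympos. Pure Math.} 14 (1970), 165--184.
\bibitem{Ma} J. N. Mather, Commutators of diffeomorphisms, \emph{Comment. Math. Helv.} 49 (1974), 512--528.
\bibitem{Mi} J. Milnor, \emph{Lectures on the h-Cobordism Theorem}, Princeton Univ. Press (1965).
\bibitem{Mo} J. Moser, On the volume elements on a manifold, \emph{Trans. Amer. Math. Soc.} 120 (1965), 286--294.
\bibitem{N1} J. M. Noble, Time homogeneous diffusions with a given marginal at a deterministic time, \emph{Stochastic Process. Appl.} 123 (2013), 675--718.
\bibitem{N2} J. M. Noble, Time homogeneous diffusion with drift and killing to meet a given marginal, \emph{Stochastic Process. Appl.} 125 (2015), 1500--1540.
\bibitem{Pa} J. Palis, Vector fields generate few diffeomorphisms, \emph{Bull. Amer. Math. Soc.} 80 (1974), 503--505.
\bibitem{RZ} D. Ruiz-Balet and E. Zuazua, Neural ODE control for classification, approximation, and transport, \emph{SIAM Rev.} 65 (2023), 735--773.
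\bibitem{Thu} W. Thurston, Foliations and groups of diffeomorphisms, \emph{Bull. Amer. Math. Soc.} 80 (1974), 304--307.
\bibitem{Yo} J.-C. Yoccoz, Conjugaison diff\'erentiable des diff\'eomorphismes du cercle dont le nombre de rotation v\'erifie une condition diophantienne, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 17 (1984), 333--359.
\end{thebibliography}

\end{document}
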